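\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\Pr{\mathbb{P}}
\def\Ex{\mathbb{E}}
\def\tr{\operatorname{tr}}
\def\Lo{\mathsf{L}}
\def\Di{\mathsf{D}}
\def\Up{\mathsf{U}}
\def\Sw{\mathsf{S}}

\title{Resonances and equidistribution of random character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limiting distribution of the non-elementary representations in $SL_2(\C)$ of a random finitely presented group. For $r$ generators and $k<r$ relators of length $n$, the integration current of the representation variety, divided by $n^{3k}$, converges almost surely to $24^{-k}T^{3k}$, where $T$ is the bifurcation current of Deroin and Dujardin. In deficiency one this gives an asymptotic formula for the number of characters in a relatively compact region.
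\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be the free group on $x_1,\ldots,x_r$, with $r\geq2$, let $G=SL_2(\C)$, and let $R=Hom(F,G)=G^r\subset\C^{4r}$. Each $g\in F$ defines a polynomial map $g:R\to G$ by $g(\rho)=\rho(g)$, of degree at most the length of $g$. A tuple of words $\mathbf w=(w_1,\ldots,w_k)$ defines a group and a subscheme of $R$,
\begin{equation}
\Gamma_{\mathbf w}=\langle x_1,\ldots,x_r\mid w_1,\ldots,w_k\rangle,\qquad R_{\mathbf w}=Hom(\Gamma_{\mathbf w},G).
\end{equation}
The scheme $R_{\mathbf w}$ is cut out by the $3k$ equations $(w_i)_{11}=1$, $(w_i)_{12}=(w_i)_{21}=0$.

A \emph{random word} of length $n$ is a product of $n$ independent letters, each uniform on $\{x_1^{\pm1},\ldots,x_r^{\pm1}\}$. We take the $w_i$ to be independent random words of length $n$, and ask where in $R$ the representations of $\Gamma_{\mathbf w}$ lie as $n$ grows. An event holds \emph{with overwhelming probability} if, for some $c>0$ and all large $n$, it fails with probability at most $e^{-cn}$.

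\subsection{The limit current}

Let $R^\circ\subset R$ be the Zariski open set of representations with Zariski dense image. Those which are not conjugate into $SU(2)$ form the open set $\Omega\subset R^\circ$ of non-elementary representations. We normalize $dd^c$ so that $dd^c\log|z|=\delta_0$ on $\C$.

\begin{definition}
The Lyapunov exponent and the bifurcation current are
\begin{equation}
\chi(\rho)=\lim_{n\to\infty}\frac1n\Ex\log\|w(\rho)\|,\qquad T=dd^c\chi,
\end{equation}
where $w$ is a random word of length $n$ and $\|\cdot\|$ is the operator norm.
\end{definition}

The function $\chi$ is plurisubharmonic on $R$. On $\Omega$ it is positive and continuous \cite{F}, \cite{FK}, so the powers $T^p$ are defined there \cite{BT}. Deroin and Dujardin \cite{DD} introduced $T$. They showed that its support is the bifurcation locus, and that the hypersurfaces on which a random word has a given trace equidistribute towards $T$. A relation $w=1$ has codimension three, and its three equations come from a single word. Our main result is the limit law for relations.

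\begin{theorem}\label{main}
Let $1\leq k\leq r-1$, let $\psi$ be a smooth compactly supported form of bidegree $(3r-3k,3r-3k)$ on $\Omega$, and let $\varepsilon>0$. With overwhelming probability every component of $R_{\mathbf w}\cap R^\circ$ has codimension $3k$, and
\begin{equation}
\Big|\frac1{n^{3k}}\langle[R_{\mathbf w}],\psi\rangle-\frac1{24^k}\langle T^{3k},\psi\rangle\Big|<\varepsilon .
\end{equation}
If a tuple $\mathbf w$ is drawn for each $n$, then almost surely $n^{-3k}[R_{\mathbf w}]\to24^{-k}T^{3k}$ as currents on $\Omega$. The limit is not zero.
\end{theorem}

\subsection{Resonances and the triangle inequality}

Three conditions imposed on three independent words of length $n$ give a current close to $n^3T^3$, see Proposition \ref{independent}. The factor $1/24$ has the following informal explanation. Write $w=g_1\cdots g_m$ as a product of long blocks, and place the blocks around a circle. At most points of $\Omega$ each block is close to a multiple of a rank one matrix, and the norms of the blocks essentially multiply. They fail to do so only at a few places on the circle, the resonances, each of which confines $\rho$ to a thin neighborhood of a hypersurface. A typical solution of $w=1$ has three resonances. The three arcs between them have to cancel each other, so their lengths satisfy the triangle inequality. Conversely, three simultaneous resonances whose arcs satisfy this inequality produce exactly one solution. One quarter of all inscribed triangles are acute, so the number of available triples of positions is about
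\begin{equation}
\frac14\binom n3\sim\frac{n^3}{24}.
\end{equation}
Sections \ref{local} and \ref{global} make this precise, using the estimates of Section \ref{random} and the dimension bound of Section \ref{interp}.

\subsection{The case of deficiency one and remarks}

The quotient $X=\Omega/PGL_2(\C)$ is a complex manifold of dimension $3r-3$. The function $\chi$ descends to $X$ and defines the bifurcation measure $\mu=(dd^c\chi)^{3r-3}$. Let $X_{\mathbf w}\subset X$ be the set of conjugacy classes of non-elementary representations of $\Gamma_{\mathbf w}$. In the next statement, which is proved in Section \ref{one}, they are counted without multiplicity.

\begin{theorem}\label{count}
Let $k=r-1$. The measure $\mu$ is not zero, and almost surely
\begin{equation}
\lim_{n\to\infty}\frac{\#(X_{\mathbf w}\cap O)}{n^{3r-3}}=\frac{\mu(O)}{24^{r-1}}
\end{equation}
for every relatively compact open set $O\subset X$ with $\mu(\partial O)=0$.
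\end{theorem}

For example, the group $\langle x,y\mid w\rangle$ has $(\mu(O)/24+o(1))n^3$ characters in $O$. In this case $X$ is an open subset of $\C^3$, with coordinates $\tr x$, $\tr y$, $\tr xy$.

Kozma and Lubotzky \cite{KL} showed that random groups with many relators have essentially no representations of a fixed degree. For a fixed number of relators, Becker, Breuillard and Varj\'u have announced a determination of the dimension and the irreducibility of the variety of Zariski dense characters in a semisimple group, under the generalized Riemann hypothesis; see \cite{Br} and \cite[Section 5]{BG}. These are algebraic statements, and they do not locate the representations in the classical topology. We do not rely on them. The case of the dimension statement that we need is proved unconditionally in Section \ref{interp}, from an anti-concentration theorem of Becker and Breuillard \cite{BB}. On the analytic side the closest work is \cite{DD}, see also the survey \cite{Du}; Proposition \ref{independent} is an iteration of the argument used there for one hypersurface. Our handling of resonances borrows two ideas from the theory of Schr\"odinger cocycles, namely the avalanche principle of Goldstein and Schlag \cite{GS} and the use of degree bounds to exclude multiple resonances, as in Bourgain and Goldstein \cite{BoG}.

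Both theorems concern compact subsets of the non-elementary locus. We do not decide whether a positive proportion of the characters can escape to infinity or to the elementary locus.

\section{Random products and thin sets}\label{random}

In this section we show that each independent word which has an unusually small entry at $\rho$ imposes one complex condition on $\rho$, up to an exponentially small error. We write $\Delta(g)=g_{11}$, and $v\wedge v'$ for the determinant of two vectors in $\C^2$. The degree of an algebraic set is the sum of the degrees of its components, and a set of negative dimension is empty.

We use three standard facts about an irreducible affine variety $Y$ of dimension $j$. Zeros of $j$ functions on $Y$ are always counted with intersection multiplicity, which depends only on the ideal that the functions generate.

\begin{enumerate}
\item (B\'ezout, \cite[Section 12.3]{Fu}.) The number of isolated common zeros of $j$ polynomials on $Y$ is at most $\deg Y$ times the product of their degrees. The same bound holds for the total degree, with multiplicity, of the proper components of an intersection with fewer hypersurfaces. The volume of $Y$ in a fixed ball is $O(\deg Y)$.
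\item (Rouch\'e, \cite[Section 10]{Ci}.) Let $V\subset Y$ be open and relatively compact, and let $\Phi_0,\Phi_1$ be holomorphic maps from a neighborhood of $\overline V$ to $\C^j$. If no convex combination of them vanishes on $\partial V$, they have the same finite number of zeros in $V$.
\item (Mean value inequality, \cite{MS}.) If $y\in Y$ and $f$ is holomorphic near $Y\cap B(y,s)$, then $\int_{Y\cap B(y,s)}\log^+|f|\geq(\pi^j/j!)s^{2j}\log^+|f(y)|$.
\end{enumerate}

\subsection{Large deviations}

For $\rho\in\Omega$ and a random word $g$ of length $N$, the quantity $N^{-1}\Ex\log\|g(\rho)v\|$ converges to $\chi(\rho)$ uniformly in the unit vector $v$, see \cite{F} and \cite[Chapter 4]{BQ}. Estimates of the following kind are well known consequences. We give a proof because we need uniformity in $\rho$.

\begin{lemma}\label{LD}
Let $\Xi\subset\Omega$ be compact, let $\varepsilon>0$, and let $g$ be a random word of length $p$. Each of the following holds with overwhelming probability in $p$, uniformly in $\rho\in\Xi$, in unit vectors $v,v'$, and in $t\in\C$.
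\begin{enumerate}
\item $\big|\log\|g(\rho)v\|-p\chi(\rho)\big|\leq\varepsilon p$.
\item $\|g\|\leq e^{p(\chi+\varepsilon)}$ at all points of $\Xi$ simultaneously.
\item $|v'\wedge g(\rho)v|\geq e^{-\varepsilon p}\|g(\rho)v\|$.
\item $|v'\wedge g(\rho)v-t|\geq e^{-\varepsilon p}|t|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each point of $\Xi$ has a neighborhood $V$, and an integer $N$, such that a random word $h$ of length $N$ satisfies
$$\big|\Ex\log\|hv\|-N\chi\big|<N\varepsilon/2\ \text{ on }V,\qquad \Ex\sup_V\log\|h\|<N(\inf_V\chi+\varepsilon/2),$$
for all unit vectors $v$. Cut $g$ into pieces of length $N$. Azuma's inequality gives (1) and (2) on $V$, and finitely many such $V$ cover $\Xi$.

For (3) we may assume $\varepsilon<\min_\Xi\chi$. Put $\varepsilon'=\varepsilon/10$, and let $g,h$ be independent copies, evaluated at $\rho$. Since $g^{-1}h$ is a random word of length $2p$, with overwhelming probability
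$$\|gv\|,\|hv\|\geq e^{p(\chi-\varepsilon')},\qquad\|g\|,\|h\|\leq e^{p(\chi+\varepsilon')},\qquad\|g^{-1}h\|\geq e^{2p(\chi-\varepsilon')}.$$
Suppose that in addition (3) fails for both $g$ and $h$. We use the inequality $|a\wedge b|\|c\|\leq|a\wedge c|\|b\|+|b\wedge c|\|a\|$. For a unit vector $e$ it gives
$$|v'\wedge ge|\leq e^{-\varepsilon p}\|g\|+\|gv\|^{-1}\leq2e^{p(\chi+\varepsilon'-\varepsilon)},$$
and likewise for $h$. A second application gives $\|g^{-1}h\|=\max_{e,e'}|ge\wedge he'|\leq4e^{p(2\chi+2\varepsilon'-\varepsilon)}$, a contradiction for large $p$. Hence the square of the probability that (3) fails is exponentially small.

For (4), split $g$ into halves to write $v'\wedge gv=\alpha\wedge\beta$, where $\alpha$ and $\beta$ are the images of $v'$ and $v$ under independent random words. Suppose that (4) fails with probability $\theta$, and take independent copies $\alpha_1,\alpha_2,\beta_1,\beta_2$. By two applications of the Cauchy--Schwarz inequality, it fails for all four pairs $(\alpha_i,\beta_j)$ with probability at least $\theta^4$. In that case
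$$|\alpha_1\wedge\alpha_2||\beta_1\wedge\beta_2|=|\det(\alpha_i\wedge\beta_j)|\leq5e^{-\varepsilon p}|t|^2\leq10e^{-\varepsilon p}\|\alpha_1\|\|\alpha_2\|\|\beta_1\|\|\beta_2\|.$$
By (3), this has exponentially small probability.
\end{proof}

\subsection{Cutting down a variety}

The next lemma turns a small probability into the loss of a complex dimension.

\begin{lemma}\label{cut}
Let $B'\Subset B$ be bounded open subsets of $\C^{4r}$, let $c,A>0$, and put $c'=c/20r$. Let $Z\subset R$ be an algebraic set of dimension at most $j$, and let $P,Q$ be random polynomials, all three of degree at most $p^A$. Suppose that
$$\Pr\big(|P(y)|<5|Q(y)|\big)\leq e^{-cp}\qquad\text{for all }y\in Z\cap B.$$
If $p$ is large in terms of $B,B',c,A$, then with probability at least $1-e^{-c'p}$ there is an algebraic set $Z'\subset Z$, of dimension at most $j-1$ and degree at most $p^{2A}$, such that every $y\in Z\cap B'$ with $|P(y)|<|Q(y)|$ is within $e^{-c'p}$ of $Z'$.
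\end{lemma}

\begin{proof}
By Markov's inequality we may assume that for every component $Y$ of $Z$ the set $Y\cap B\cap\{|P|<5|Q|\}$ has volume at most $e^{-cp/2}$, in the dimension of $Y$. If $Y$ is a point, or if $Q$ vanishes on $Y$, this set is empty and we discard $Y$. Otherwise consider
$$f_\zeta=\log^+\Big|\frac{4Q}{P-\zeta Q}\Big|,\qquad|\zeta|<1.$$
Off the zeros of $Q$, the average of $f_\zeta$ over the unit disc is at most $2$, and $f_\zeta=0$ where $|P|\geq5|Q|$. We can therefore choose $\zeta$ so that $P-\zeta Q$ is not identically zero on $Y$ and $\int_{Y\cap B}f_\zeta\leq3e^{-cp/2}$. Let $Z'$ be the union of the sets $Y\cap\{P=\zeta Q\}$.

Suppose that $y\in Y\cap B'$ satisfies $|P(y)|<|Q(y)|$ and that $B(y,e^{-c'p})$ misses $Z'$. Then $f_\zeta(y)\geq\log2$, and the mean value inequality bounds the integral below by a constant times $e^{-6rc'p}$. This is impossible for large $p$.
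\end{proof}

\begin{proposition}\label{thin}
Let $U\Subset\Omega$ and $\delta>0$. There is $\sigma>0$, depending only on $U$ and $\delta$, with the following property. Let $Y\subset R$ be a variety of dimension $3$ and degree at most $p^A$, and let $h_1,\ldots,h_j$, $j\leq4$, be independent random words of lengths $p_i\in[p,8p]$. If $p$ is large in terms of $U,\delta,A$, then with probability at least $1-e^{-\sigma p}$ the set
$$\{\rho\in Y\cap U:\ |\Delta(h_i)|\leq e^{p_i\chi-\delta p}\text{ for all }i\}$$
lies within $e^{-\sigma p}$ of an algebraic set $Z\subset Y$ of dimension at most $3-j$ and degree $p^{O_A(1)}$.
\end{proposition}

\begin{proof}
We use induction on $j$, starting from $Z=Y$. Condition on $h_1,\ldots,h_{j-1}$, and let $Z$ and $\sigma$ be given by the previous step. In the condition on $h_j$ we may decrease $\delta$, so that $\delta\leq\sigma$. Cover $\overline U$ by finitely many balls $B'$, with concentric balls $B\Supset B'$ such that $R\cap B\Subset\Omega$ and $\chi$ is within $\delta/100$ of a constant $\chi_B$ on $R\cap B$. By Lemma \ref{LD}(1) and (3), Lemma \ref{cut} applies on each $B$ to $P=\Delta(h_j)$ and the constant $Q=e^{p_j\chi_B-\delta p/2}$.

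Let $\rho$ belong to the set in question and let $y\in Z$ be within $e^{-\delta p}$ of $\rho$. Both points lie in one ball $B'$. By Lemma \ref{LD}(2) we may assume $|P|\leq e^{p_j\chi_B+\delta p/10}$ on $R\cap B$, and then the Cauchy estimates give $|P(y)|<Q$. Thus $y$, and hence $\rho$, is exponentially close to the union of the sets $Z'$ given by Lemma \ref{cut}. None of the exponential rates depends on $A$.
\end{proof}

When $j=3$ the set $Z$ is finite, of polynomial size. In that case the connected subsets of the set in Proposition \ref{thin} have diameter at most $e^{-\sigma p/2}$.

\subsection{Independent hypersurfaces}

\begin{proposition}\label{independent}
Let $h_1,\ldots,h_j$, $j\leq3r$, be independent random words with lengths $p_i$ comparable to $n$. Let $\gamma_1,\ldots,\gamma_j$ be uniform on the unit circle, independent of each other and of the words, and let $D_i$ be the divisor of $\Delta(h_i)+\gamma_i$. Almost surely the $D_i$ intersect properly. For every test form $\psi$ on $\Omega$ and every $\varepsilon>0$, with overwhelming probability
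$$\Big|\frac{\langle[D_1\cdots D_j],\psi\rangle}{p_1\cdots p_j}-\langle T^j,\psi\rangle\Big|<\varepsilon.$$
\end{proposition}

\begin{proof}
We use induction on $j$. Condition on $Z=D_1\cdots D_{j-1}$, a cycle of degree $O(n^{j-1})$. For almost all $\gamma_j$ the function $f=\Delta(h_j)+\gamma_j$ vanishes identically on no component of $Z$, and then $\langle[Z\cdot D_j],\psi\rangle=\int_Z\log|f|\,dd^c\psi$. The average of $\big|\log|f|\big|$ over $\gamma_j$ is $O(n)$ on the support of $\psi$, whatever $h_j$ is. So for each $\varepsilon'>0$, Lemma \ref{LD} gives
$$\Ex\,\Big(\big|p_j^{-1}\log|f|-\chi\big|-\varepsilon'\Big)^+\leq e^{-cn}$$
uniformly on this support. Integrate over $Z$ and apply Markov's inequality. With overwhelming probability $p_j^{-1}\langle[Z\cdot D_j],\psi\rangle=\int_Z\chi\,dd^c\psi+O(\varepsilon'n^{j-1})$. Now approximate the continuous form $\chi\,dd^c\psi$ uniformly by a test form, and use the inductive hypothesis together with $T^j=dd^c(\chi T^{j-1})$.
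\end{proof}

\section{Interpolation and the dimension of $R_{\mathbf w}$}\label{interp}

In this section we show that $R_{\mathbf w}\cap R^\circ$ has no component of excess dimension. The argument is an instance of the polynomial method, as used for incidences of lines by Guth and Katz \cite{GK}. We will need it again for tangent vectors, so we let $H$ be either $G\subset\C^4$ or $SL_2(\C[\epsilon]/\epsilon^2)\subset\C^8$. In both groups inversion and translations are linear in the coordinates.

\begin{definition}
A subset $\mathcal K\subset H^r$ is diffuse if there are $C,c>0$ such that
$$\Pr\big(\Phi(w(\rho))=0\big)\leq CE^Ce^{-cn}$$
for all $\rho\in\mathcal K$, all $n,E\geq1$, and all polynomials $\Phi$ of degree at most $E$ which are not identically zero on $H$. Here $w$ is a random word of length $n$.
\end{definition}

Substituting one word at a time, we get a bound of the same form for polynomials on $H^k$ and $k$ independent words. The following is a special case of \cite[Theorem 1.3]{BB}.

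\begin{theorem}[Becker, Breuillard]\label{BBthm}
There are $C,c>0$, depending only on $r$, such that for every $\rho\in R^\circ$ and every proper closed subvariety $V\subset G$, a random word of length $n$ satisfies $\Pr(w(\rho)\in V)\leq C\deg(V)e^{-cn}$. If $V$ is a subgroup, the factor $C\deg(V)$ can be omitted.
\end{theorem}

The hypothesis in \cite{BB} is that a letter has probability bounded away from $1$ of lying in any one coset of a proper algebraic subgroup. It holds here because the words of even length have Zariski dense image. In particular $R^\circ$ is diffuse.

\begin{proposition}\label{avoid}
Let $\mathcal K\subset H^r$ be diffuse and let $j<k\dim H$. There are $C,c>0$ with the following property. If $Y\subset H^r$ is an algebraic set of dimension at most $j$ and degree at most $D$, and $\mathbf t\in F^k$ is a fixed tuple of words of length at most $D$, then
$$\Pr\big(\mathbf w(\rho)=\mathbf t(\rho)\text{ for some }\rho\in Y\cap\mathcal K\big)\leq CD^Ce^{-cn}.$$
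\end{proposition}

\begin{proof}
We use induction on $j$, the case $j=-1$ being empty. We may assume that $Y$ is irreducible of dimension $j$, that $D\geq n$, and that the probability $\theta$ in question is positive. Split the words into halves, $\mathbf w=\mathbf w'\mathbf b$, and put $\mathbf a=\mathbf w'^{-1}\mathbf t$. Then $\mathbf a$ and $\mathbf b$ are independent, and they agree at some point of $Y\cap\mathcal K$ with probability $\theta$. Let $\mathcal A$ be the set of values of $\mathbf a$ for which the conditional probability of this event is at least $\theta/2$. We have $\Pr(\mathcal A)\geq\theta/2$.

Let $\mathcal P_s$ and $\mathcal Q_s$ be the spaces of functions on $Y$ and on $H^k$ given by polynomials of degree at most $s$. With $d=k\dim H$, linear projections give $\dim\mathcal P_s\geq s^j/j!$ and $\dim\mathcal Q_s\geq s^d/d!$. In the other direction $\dim\mathcal P_s\leq D\binom{s+j}{j}$ by \cite{Ch}. Since $d>j$, there is a positive integer $E\leq CD^C/\theta$ such that
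\begin{equation}\label{dimcount}
\dim(\mathcal P_E\otimes\mathcal Q_E)>NM,\qquad\text{where }N=\dim\mathcal P_{3DE},\quad M=\lceil8N/\theta\rceil.
\end{equation}
It suffices to prove a bound $\theta\leq C(DE)^Ce^{-cn}$.

Apply the inductive hypothesis to the random tuple $\mathbf b$, a fixed target $\mathbf a$, and the zero set of a non-zero $f\in\mathcal P_{3DE}$. If the resulting bound exceeds $\theta/4$ we are done. Otherwise the following holds.
\begin{enumerate}
\item[($*$)] For every $\mathbf a\in\mathcal A$ and every non-zero $f\in\mathcal P_{3DE}$, with probability at least $\theta/4$ the tuple $\mathbf b$ agrees with $\mathbf a$ at a point of $Y\cap\mathcal K$ where $f\neq0$.
\end{enumerate}
Take independent copies $\mathbf b_1,\ldots,\mathbf b_M$. For $\mathbf a\in\mathcal A$, consider the space of $f\in\mathcal P_{3DE}$ which vanish wherever $\mathbf a$ agrees with one of $\mathbf b_1,\ldots,\mathbf b_i$. By ($*$), as long as this space is non-zero its dimension drops at the next step with probability at least $\theta/4$. So it is zero for $i=M$ with probability at least $1/2$. Fix $\mathbf b_1,\ldots,\mathbf b_M$ so that this happens for all $\mathbf a$ in a set $\mathcal A'$ of probability at least $\theta/4$.

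By \eqref{dimcount} there is a non-zero $\Phi\in\mathcal P_E\otimes\mathcal Q_E$ with $\Phi(\rho,\mathbf b_i(\rho))=0$ on $Y$ for all $i$. For $\mathbf a\in\mathcal A'$ the function $\Phi(\rho,\mathbf a(\rho))$ belongs to the space just considered, so it vanishes on $Y$. By ($*$) there is $\rho_0\in Y\cap\mathcal K$ with $\Phi(\rho_0,\cdot)\neq0$. As $\mathcal K$ is diffuse, we get $\theta/4\leq\Pr(\mathcal A')\leq CE^Ce^{-cn}$.
\end{proof}

\begin{proposition}\label{dimension}
For $1\leq k\leq r-1$, with overwhelming probability every component of $R_{\mathbf w}\cap R^\circ$ has codimension $3k$.
\end{proposition}

\begin{proof}
The codimension is at most the number of equations. There are countably many tuples $\mathbf w$, so a very general affine subspace $\Pi\subset\C^{4r}$ of codimension $3r-3k+1$ meets each of the sets $R_{\mathbf w}\cap R^\circ$ that has dimension greater than $3r-3k$. Apply Proposition \ref{avoid} to $\mathcal K=R^\circ$ and $Y=R\cap\Pi$, which has dimension $3k-1$.
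\end{proof}

\section{Local equations from a factorization}\label{local}

In this section we study one relation $w=1$ on a threefold. Fix a compact set $\Xi$ and an open set $U$ with $\Xi\subset U\Subset\Omega$. Let $Y\subset R$ be an irreducible variety of dimension $3$, which does not depend on $w$ and whose degree is bounded by a fixed power of $n$. All estimates will be uniform in $Y$. A \emph{solution} is a point of $Y$ at which $w=1$, counted with multiplicity.

We will choose a large integer $K$ depending only on $U$, then fix an integer $m$ which is large in terms of $U$ and $K$, and finally let $n\to\infty$. The constants implied by $O(\cdot)$ in exponents are absolute.

\subsection{Blocks and resonances}

Write $w=g_1\cdots g_m$, where the lengths of the blocks $g_i$ differ from $\ell=n/m$ by less than one. Indices are taken modulo $m$. An \emph{arc} $I$ is a cyclic interval of blocks, $|I|$ is the number of its blocks, and $g_I$ is their product. We abbreviate $\Delta(g_I)$ as $\Delta(I)$, and put
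$$q=q(\rho)=e^{\ell\chi(\rho)},\qquad\eta=1/100m.$$

\begin{definition}
The block $i$ is resonant at $\rho$ if $|\Delta(g_i)|<q^{1-\eta}$ or $|\Delta(g_ig_{i+1})|<q^{2-\eta}$. An arc is good at $\rho$ if it contains no resonant block. A cyclically ordered triple $\tau=(i_1,i_2,i_3)$, with repetitions allowed, controls $\rho$ if every resonant block lies in one of the clusters $[i_\nu-1,i_\nu+1]$. The windows of $\tau$ are the arcs $[i_\nu-K-1,i_\nu+K+1]$.
\end{definition}

With overwhelming probability the following three statements hold, and we assume them from now on.

\begin{enumerate}
\item[(a)] We have $\|g_i\|\leq q^{1+\eta}$ on a fixed neighborhood of $\overline U$, for all $i$.
\item[(b)] No point of $Y\cap U$ has four resonant blocks at pairwise distance at least $2$. In particular every point of $Y\cap U$ is controlled by some triple.
\item[(c)] If $J_1,J_2,J_3$ are disjoint arcs with $K\leq|J_\nu|\leq2K+3$, then every connected subset of $\{\rho\in Y\cap U:|\Delta(J_\nu)|\leq q^{|J_\nu|-K/2},\ \nu=1,2,3\}$ has diameter less than $\inf_Uq^{-10}$.
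\end{enumerate}

Statement (a) is Lemma \ref{LD}(2), and (b) is Proposition \ref{thin} with $j=4$. For (c) we use the same proposition with $j=3$, $p=K\ell/2$ and $\delta=\inf_U\chi$. The rate $\sigma$ does not depend on $K$ or $m$, so (c) holds if $K$ is large in terms of $U$.

By (a), the continuity of $\chi$ and the Cauchy estimates, we have
\begin{equation}\label{lip}
\|g_I\|\leq q^{|I|+1},\qquad\|g_I(\rho)-g_I(\rho')\|\leq q^{|I|+1}|\rho-\rho'|
\end{equation}
for every arc $I$, whenever $\rho\in U$ and $|\rho-\rho'|\leq1/n$. For such points $q(\rho')=q(\rho)^{1+o(1)}$, so it does not matter at which of them $q$ is evaluated. The next lemma is a form of the avalanche principle \cite{GS}.

\begin{lemma}\label{avalanche}
Let $A$ be good at $\rho_0\in\Xi$. Then $|\Delta(A)|\geq q^{|A|-1}$ on the ball $B(\rho_0)\subset R$ of radius $q(\rho_0)^{-5}$ about $\rho_0$.
\end{lemma}

\begin{proof}
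For $f,g,h\in G$ we have $\Delta(fgh)\Delta(g)=\Delta(fg)\Delta(gh)+f_{12}h_{21}$. We show by induction on $|A|$ that $|\Delta(A)|\geq q^{(1-3\eta)|A|}$ at $\rho_0$. This is clear if $|A|\leq1$. Otherwise write $g_A=fgh$, where $g,h$ are the last two blocks. Then
$$\Big|\frac{\Delta(fgh)}{\Delta(fg)}\Big|\geq\Big|\frac{\Delta(gh)}{\Delta(g)}\Big|-\frac{\|f\|\|h\|}{|\Delta(g)\Delta(fg)|}\geq q^{1-2\eta}-1\geq q^{1-3\eta}.$$
The statement on the ball now follows from \eqref{lip}.
\end{proof}

Introduce the matrices
$$\Lo(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix},\quad\Di(t)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\quad\Up(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad\Sw(t)=\begin{pmatrix}0&t\\-t^{-1}&0\end{pmatrix}.$$
If $\Delta(g)\neq0$ then $g=\Lo(l(g))\Di(\Delta(g))\Up(u(g))$, where $l(g)=g_{21}/g_{11}$ and $u(g)=g_{12}/g_{11}$. Direct computation gives
\begin{equation}\label{memory}
u(gh)-u(h)=\frac{g_{12}}{\Delta(gh)\Delta(h)},\qquad l(gh)-l(g)=\frac{h_{21}}{\Delta(gh)\Delta(g)}.
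\end{equation}
Let $I=ACA'$ be an arc in which $|C|\leq3$ and $A,A'$ are good at $\rho_0$, or empty. On $B(\rho_0)$ we define
\begin{equation}\label{zdef}
z(I)=\frac{\Delta(I)}{\Delta(A)\Delta(A')}=\begin{pmatrix}1&u(A)\end{pmatrix}g_C\begin{pmatrix}1\\l(A')\end{pmatrix}.
\end{equation}
The denominator has modulus $q^{|I|+O(1)}$, and $|u(A)|,|l(A')|\leq q^2$. If $J$ is obtained from $I$ by deleting the blocks at distance more than $K$ from $C$, then \eqref{memory} gives
\begin{equation}\label{trunc}
|z(I)-z(J)|\leq q^{-2K+O(1)}\qquad\text{on }B(\rho_0).
\end{equation}

The \emph{sides} of $\tau$ are the numbers of steps $s_\nu$ from $i_\nu$ to $i_{\nu+1}$, so that $s_1+s_2+s_3=m$. Suppose that $\tau$ controls a solution in $\Xi$. The longest side $s$ contains a good arc $A$ with $|A|=s-3$, and $g_A^{-1}$ is the product over the complementary arc. Comparing norms gives $s-4\leq m-s+4$, which is the triangle inequality
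\begin{equation}\label{triangle}
\max_\nu s_\nu\leq m/2+4.
\end{equation}
We call $\tau$ \emph{acute} if $\max s_\nu\leq m/2-2K$, and \emph{right} if $m/2-2K<\max s_\nu\leq m/2+4$. The sides of an acute triple are at least $4K$, so its windows are disjoint.

\subsection{Acute triples}

For three arcs $\mathbf I=(I_1,I_2,I_3)$ we put
$$W(\mathbf I)=\{\rho\in Y\cap U:\ |\Delta(I_\nu)|<q^{|I_\nu|-K},\ \nu=1,2,3\}.$$

\begin{proposition}\label{acute}
Let $\tau$ control $\rho_0\in Y\cap\Xi$. Let $I_\nu\ni i_\nu$ be disjoint arcs of at least $2K+3$ blocks, such that $I_\nu$ meets no cluster except that of $i_\nu$. Let $J_\nu$ be the intersection of $I_\nu$ with the window of $i_\nu$, and let $|\gamma_\nu|\leq1$.
\begin{enumerate}
\item If $\rho_0\in W(\mathbf I)$, then its connected component $V$ in $W(\mathbf I)$ has diameter less than $q^{-10}$. The systems $(\Delta(I_\nu)+\gamma_\nu)_\nu$ and $(\Delta(J_\nu))_\nu$ have the same finite number of zeros in $V$.
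\item Suppose that $\tau$ is acute and that each $I_\nu$ contains the window of $i_\nu$. Then the number in (1) is also the number of solutions in $V$. Moreover, if $\rho_0$ is a solution then $\rho_0\in W(\mathbf I)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use \eqref{zdef}, with $C$ the part of the cluster of $i_\nu$ which lies in $I_\nu$. By \eqref{trunc}, the set $W(\mathbf I)\cap B(\rho_0)$ is contained in the set of (c). A path in $V$ starting at $\rho_0$ therefore cannot reach the boundary of $B(\rho_0)$, and the bound on the diameter follows. On $\overline V$ we have $|z(I_\nu)|\leq q^{-K+O(1)}$ for all $\nu$. At each point of $\partial V$ we have $|z(I_\nu)|\geq q^{-K-O(1)}$ for some $\nu$. Since $K$ is large, Rouch\'e's theorem shows that all holomorphic systems which are within $q^{-2K+O(1)}$ of $(z(I_\nu))_\nu$ on $\overline V$ have the same number of zeros in $V$. After division by units, both systems in (1) are of this kind.

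For (2), a cyclic rotation of $w$ has the form $C_1A_1C_2A_2C_3A_3$, where the $C_\nu$ are the clusters and the $A_\nu$ are good arcs with $|A_\nu|=s_\nu-3$. On $B(\rho_0)$ put $a_\nu=\Delta(A_\nu)$ and
\begin{equation}\label{Xdef}
X_\nu=\Up(u(A_{\nu-1}))\,g_{C_\nu}\,\Lo(l(A_\nu))=\begin{pmatrix}z_\nu&b_\nu\\c_\nu&d_\nu\end{pmatrix}.
\end{equation}
Then $w$ is conjugate to $X_1\Di(a_1)X_2\Di(a_2)X_3\Di(a_3)$. We have $\|X_\nu\|\leq q^{O(1)}$ and $|a_\nu|=q^{s_\nu+O(1)}$. By \eqref{trunc}, both $z_\nu$ and $z(I_\nu)$ are within $q^{-2K+O(1)}$ of $z(J_\nu)$. Since $\tau$ is acute,
\begin{equation}\label{small}
\Big|\frac{a_{\nu+1}}{a_{\nu-1}a_\nu}\Big|=q^{2s_{\nu+1}-m+O(1)}\leq q^{-4K+O(1)}.
\end{equation}
At a solution $X_1^{-1}=\Di(a_1)X_2\Di(a_2)X_3\Di(a_3)$. The lower right entry reads $z_1=(X_2\Di(a_2)X_3)_{22}/a_1a_3$, so $|z_1|\leq q^{-4K+O(1)}$. The same holds for $z_2$ and $z_3$, and the last assertion follows.

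On $\overline V$ the products $z_\nu d_\nu$ are small, so $|b_\nu c_\nu|\geq1/2$ and $|b_\nu|=q^{O(1)}$. There we can write $X_\nu=\Lo(d_\nu/b_\nu)\Sw(b_\nu)\Lo(z_\nu/b_\nu)$. It follows that $w$ is conjugate to $\prod_\nu\Sw(\beta_\nu)\Lo(t_\nu)$, where
$$\beta_\nu=a_{\nu-1}b_\nu,\qquad t_\nu=\frac{z_\nu}{b_\nu}+\frac{d_{\nu+1}}{a_\nu^2b_{\nu+1}}.$$
Moving the third factor to the other side, the equation $w=1$ becomes
$$\begin{pmatrix}\beta_1\beta_2t_1t_2-\beta_1/\beta_2&\beta_1\beta_2t_1\\-\beta_2t_2/\beta_1&-\beta_2/\beta_1\end{pmatrix}=\begin{pmatrix}0&-\beta_3\\1/\beta_3&\beta_3t_3\end{pmatrix}.$$
Three of these entries say that $t_\nu=-\beta_{\nu+2}/\beta_\nu\beta_{\nu+1}$, and the upper left entry is a consequence of them. So the ideal of $w=1$ near $\overline V$ is generated by the three functions
$$E_\nu=z_\nu+\frac{b_\nu d_{\nu+1}}{a_\nu^2b_{\nu+1}}+\frac{a_{\nu+1}b_{\nu+2}}{a_{\nu-1}a_\nu b_{\nu+1}}.$$
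By \eqref{small} these are within $q^{-2K+O(1)}$ of the $z(I_\nu)$, so the first paragraph applies to them.
\end{proof}

We record two upper bounds. Take the $I_\nu$ to be the windows of an acute triple $\tau$, sum over the components $V$, and apply B\'ezout's theorem to $(\Delta(J_\nu))_\nu$. This gives
\begin{equation}\label{bound1}
\#\{\text{solutions in }\Xi\text{ controlled by }\tau\}\leq C\ell^3\deg Y,
\end{equation}
where $C$ depends only on $U$. A zero of $(\Delta(I_\nu)+\gamma_\nu)_\nu$ in $Y\cap\Xi$ always lies in $W(\mathbf I)$. So for any $\tau$ and $\mathbf I$ as in the proposition we get in the same way
\begin{equation}\label{bound2}
\#\{\text{zeros of }(\Delta(I_\nu)+\gamma_\nu)_\nu\text{ in }Y\cap\Xi\text{ controlled by }\tau\}\leq C\ell^3\deg Y.
\end{equation}

\subsection{Right triples}

A solution may have only two resonances, at nearly opposite points of the circle. The third equation then involves the whole word, and it needs a separate argument.

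\begin{proposition}\label{right}
With overwhelming probability, the solutions in $\Xi$ which are controlled by a right triple are isolated, and their number is at most $Cn^3\deg Y/m$. The constant $C$ depends only on $U$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be a large integer, to be chosen in terms of $U$. Let $\rho_0$ be such a solution, and number the triple so that its longest side runs from $i_1$ to $i_2$. If $i_3$ is at distance more than $\Lambda K+2$ from both $i_1$ and $i_2$, let $C_1,C_2$ be the clusters of $i_1,i_2$, and put $h=K$. Otherwise extend one of these two clusters to an arc containing the cluster of $i_3$, and put $h=\Lambda K+5$. Set $K'=\Lambda h$. In both cases a rotation of $w$ has the form $C_1A_1C_2A_2$, where
$$|C_\nu|\leq h,\qquad|A_\nu|=m/2+O(h),$$
and where $A_1$, the first $K'$ blocks $A'$ of $A_2$, and the last $K'$ blocks $A''$ of $A_2$ are good at $\rho_0$. There are at most $Cm$ possibilities for $(C_1,C_2,h)$. We fix one of them, and bound the number of the corresponding solutions by $C\ell^2n\deg Y$. Let $J_\nu$ be $C_\nu$ extended by $K'$ blocks on each side, and put
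$$Q=(g_{A_2}g_{C_1})_{12},\qquad P=(g_{A_1}g_{C_2})_{12}+Q,$$
$$W=\{\rho\in Y\cap U:\ |\Delta(J_\nu)|<q^{|J_\nu|-K'}\ (\nu=1,2),\quad|P|<q^{m/2-K'}\}.$$

\emph{The local equations.} At $\rho_0$ we have $g_{A_2}^{-1}=g_{C_1}g_{A_1}g_{C_2}$, so $\|g_{A_2}\|\geq q^{m/2-O(h)}$. The decompositions $\Lo\Di\Up$ of $g_{A'}$ and $g_{A''}$ show that the second row of $g_{A_2}$ is $l(A')$ times the first, and that the second column is $u(A'')$ times the first, up to errors of size $q^{|A_2|-2K'+O(1)}$. For large $\Lambda$ this forces $|\Delta(A_2)|\geq q^{m/2-O(h)}$. By \eqref{lip} this bound persists on a ball $B\subset B(\rho_0)$ of radius $q^{-\kappa h}$ about $\rho_0$, where $\kappa$ is an absolute constant.

Define $a_\nu$ and $X_\nu$ on $B$ by \eqref{Xdef}, with indices modulo $2$, and define $z(J_\nu)$ by \eqref{zdef} with $C=C_\nu$. By \eqref{memory} we have $\|X_\nu\|\leq q^{O(h)}$ and $|z_\nu-z(J_\nu)|\leq q^{-2K'+O(h)}$. Also $Q=a_2b_1$ and $P=a_1b_2+a_2b_1$. The equation $w=1$ reads $X_1\Di(a_1)=\Di(a_2)^{-1}X_2^{-1}$, and three of its entries are, up to units,
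$$E_1=z_1-\frac{d_2}{a_1a_2}=0,\qquad E_2=z_2-\frac{d_1}{a_1a_2}=0,\qquad P=0.$$
As $m$ is large, $|E_\nu-z(J_\nu)|\leq q^{-2K'+O(h)}$ on $B$. In particular $\rho_0\in W$. On $\overline W\cap B$ we have $|z_\nu|\leq q^{-K'+O(h)}$, hence $|b_\nu|\geq q^{-O(h)}$. There the fourth entry follows from the other three by comparing determinants, so $E_1,E_2,P$ generate the ideal of $w=1$. We also get
$$W\cap B\subset S:=W\cap\{|Q|\geq q^{m/2-\kappa'h}\}$$
for an absolute constant $\kappa'$.

\emph{The set $S$ has small components.} This set does not depend on $\rho_0$. Apply Proposition \ref{thin} to $g_{J_1}$ and $g_{J_2}$, with $p=K'\ell/2$. Each point of $S$ is within $q^{-\sigma_1K'}$ of a point $y$ of an algebraic set $Z$ of dimension at most one. Here $Z$ has polynomial degree and depends only on the blocks in $J_1\cup J_2$, while $\sigma_1\in(0,1)$ depends only on $U$. If $\Lambda$ is large, \eqref{lip} gives
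$$|P(y)|<e^{-\varepsilon K'\ell}|Q(y)|,\qquad\varepsilon=\tfrac12\sigma_1\inf_U\chi.$$
Choose an arc $I\subset A_1$ of $K'$ blocks which misses $J_1\cup J_2$, and condition on all blocks outside $I$. This fixes $Z$ and $Q$. At a given point $y$ we then have $P(y)=v'\wedge g_I(y)v+Q(y)$ for fixed non-zero vectors $v,v'$. By Lemma \ref{LD}(4), Lemma \ref{cut} applies to $P$ and $e^{-\varepsilon K'\ell}Q$ near $\overline U$, with $p=K'\ell$ and a rate depending only on $U$. So with overwhelming probability $S$ lies close to a finite set of polynomial size, and its connected subsets have diameter at most $q^{-\sigma_2K'}$, where $\sigma_2>0$ depends only on $U$. We require $\sigma_2\Lambda>2\kappa$.

\emph{The count.} It follows that the component $V$ of $\rho_0$ in $W$ is relatively compact in $B$. At a point of $\partial V$, either $P\neq0$ or $|z(J_\nu)|\geq q^{-K'-O(h)}$ for some $\nu$. By Rouch\'e's theorem, the number of solutions in $V$ equals the number of zeros of $(\Delta(J_1),\Delta(J_2),P)$ in $V$, and it is finite. The sum over all such components $V$ is at most $C\ell^2n\deg Y$ by B\'ezout's theorem.
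\end{proof}

\section{Equidistribution of $R_{\mathbf w}$}\label{global}

In this section we combine the local counts to replace each relation by a sum of intersections of independent hypersurfaces. We keep the notation of Section \ref{local} and take $m=M^2$. Group the blocks into $M$ consecutive \emph{sectors}, each consisting of $M$ blocks. To each sector $I$ we attach a point $\gamma_I$ of the unit circle and the divisor $D_I$ of $\Delta(I)+\gamma_I$.

\begin{definition}
A set $\mathbf I$ of three sectors is admissible if its three sides, measured in sectors, are at most $M/2-2$. We put
\begin{equation}
\Sigma(w)=\sum_{\mathbf I\text{ admissible}}D_{I_1}\cdot D_{I_2}\cdot D_{I_3}.
\end{equation}
\end{definition}

There are $M^2/8+O(M)$ ways to write $M$ as an ordered sum of three integers which are at most $M/2-2$. Hence there are $M^3/24+O(M^2)$ admissible sets. Their sides are at least $4$, so their sectors are not adjacent.

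\begin{proposition}\label{compare}
Let $Y$ be an effective $3$-cycle on $R$ whose degree is bounded by a fixed power of $n$, and let $\varphi$ be a smooth function supported in $\Xi$. For each large $M$, with overwhelming probability, uniformly in $Y$, we have
\begin{equation}
\big|\langle Y\cdot[w=1],\varphi\rangle-\langle Y\cdot\Sigma(w),\varphi\rangle\big|\leq\frac CM\,n^3\deg Y
\end{equation}
for all choices of the $\gamma_I$, and all the intersection points in $\Xi$ are isolated. The constant $C$ depends only on $U$ and $\varphi$.
\end{proposition}

\begin{proof}
By a union bound we may assume that $Y$ is irreducible. Say that a triple $\tau$ \emph{fits} an admissible set $\mathbf I$ if its three windows lie in the three sectors of $\mathbf I$, one in each. Such a triple is acute. Let $\mathcal V(\mathbf I)$ be the set of components of $W(\mathbf I)$ which contain a point of $\Xi$ controlled by a triple that fits $\mathbf I$.

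By Proposition \ref{acute}, each $V\in\mathcal V(\mathbf I)$ contains as many solutions as points of $Y\cdot D_{I_1}\cdot D_{I_2}\cdot D_{I_3}$, and it has exponentially small diameter. By Lemma \ref{avalanche}, a sector $I$ outside $\mathbf I$ satisfies $|\Delta(I)|\geq q^{|I|-1}$ on $V$. So the components attached to different admissible sets are disjoint. Together they contribute $o(n^3\deg Y)$ to the difference we are estimating. It remains to count the points of $\Xi$ on either side which have not been matched.

An unmatched solution is controlled by a right triple, or by an acute triple which fits no admissible set. This follows from \eqref{triangle} and the last assertion of Proposition \ref{acute}. Solutions of the first kind are bounded by Proposition \ref{right}. An acute triple which fits no admissible set has either an entry within $K+1$ of the end of a sector, or a side within $3M$ of $m/2$. There are $O(KMm^2)$ such triples. By \eqref{bound1} they control at most $CMm^2\ell^3\deg Y=Cn^3\deg Y/M$ solutions.

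At a point of $Y\cap D_{I_1}\cap D_{I_2}\cap D_{I_3}$ in $\Xi$, each $I_\nu$ contains a resonant block $i_\nu$, by Lemma \ref{avalanche}. By (b) the triple $(i_1,i_2,i_3)$ controls the point. If the point is unmatched, then some $i_\nu$ is within $K+1$ of the end of its sector. The triple determines $\mathbf I$, so \eqref{bound2} gives the same bound for the total number of these points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a large $M$ and form $\Sigma_j=\Sigma(w_j)$, with all the $\gamma_I$ independent and uniform. By Proposition \ref{dimension} we may assume that $\{w_1=\cdots=w_j=1\}$ has codimension $3j$ in $R^\circ$ for every $j\leq k$. For almost all $\gamma_I$ the intersections
$$Z_j=[w_1=1]\cdots[w_j=1]\cdot\Sigma_{j+1}\cdots\Sigma_k,\qquad0\leq j\leq k,$$
are then proper on $R^\circ$. Since $R_{\mathbf w}$ is a complete intersection there, $Z_k=[R_{\mathbf w}]$.

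We compare $Z_j$ with $Z_{j-1}$. They have the form $Z\cdot[w_j=1]$ and $Z\cdot\Sigma_j$ for a cycle $Z$ which is independent of $w_j$. The closure of $Z$ has dimension $d+3$, where $d=3r-3k$, and degree at most $Cn^{3k-3}$, with $C$ independent of $M$. The form $\psi$ is a finite sum of forms $\varphi\,\pi^*(dt)$, where $\varphi$ is a test function on $\Omega$, $\pi:\C^{4r}\to\C^d$ is linear, and $dt$ is the volume form of $\C^d$. For almost all $t$ the slice $Y_t=Z\cdot\pi^{-1}(t)$ is an effective $3$-cycle, possibly zero, of degree at most $\deg Z$. By slicing and the associativity of proper intersections,
$$\langle Z_j-Z_{j-1},\varphi\,\pi^*(dt)\rangle=\int\big\langle Y_t\cdot[w_j=1]-Y_t\cdot\Sigma_j,\varphi\big\rangle\,dt.$$
The integral is over a bounded set, and the integrand is $O(n^{3k})$ by B\'ezout's theorem. Condition on $Z$ and apply Proposition \ref{compare} to the closure of each $Y_t$. By Fubini's theorem and Markov's inequality, with overwhelming probability its conclusion fails only on a set of $t$ of exponentially small measure. Summing over $j$, we obtain
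$$|\langle[R_{\mathbf w}]-\Sigma_1\cdots\Sigma_k,\psi\rangle|\leq Cn^{3k}/M$$
with overwhelming probability, where $C$ does not depend on $M$.

The cycle $\Sigma_1\cdots\Sigma_k$ is a sum of $(M^3/24+O(M^2))^k$ terms. Each term is an intersection of $3k$ divisors attached to independent words of length $(1+o(1))n/M$. By Proposition \ref{independent}, with overwhelming probability
$$n^{-3k}\langle\Sigma_1\cdots\Sigma_k,\psi\rangle=24^{-k}\langle T^{3k},\psi\rangle+O(1/M).$$
Choosing $M$ large in terms of $\psi$ and $\varepsilon$ proves the inequality in the theorem. The currents $n^{-3k}[R_{\mathbf w}]$ have locally bounded mass, so almost sure convergence follows from the Borel--Cantelli lemma applied to a countable dense set of test forms. Finally, $T^{3r-3}\neq0$ on $\Omega$ by Proposition \ref{nonzero} below, and therefore $T^{3k}\neq0$.
\end{proof}

\section{Groups of deficiency one}\label{one}

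In this section $k=r-1$. The map $R^\circ\to X^\circ=R^\circ/PGL_2(\C)$ is a principal bundle over a complex manifold, on which trace functions provide local coordinates. The currents in Theorem \ref{main} are pulled back from $X$, so their convergence gives the formula of Theorem \ref{count} with points counted with multiplicity. To finish the proof of both theorems we show that $\mu\neq0$, and that the multiplicities are equal to one.

\subsection{The bifurcation measure}

\begin{proposition}\label{nonzero}
The measure $\mu$ on $X$ is not zero.
\end{proposition}

\begin{proof}
Take a representation with dense image in $SU(2)$, and choose $3r-3$ traces as local coordinates $z=x+iy$ on $X^\circ$, translated so as to vanish at its class. The nearby unitary classes form a real manifold of dimension $3r-3$ on which $y=0$. So in a small closed ball $\overline B$ about $0$, the points with $y=0$ are exactly the unitary classes, and the others lie in $X$. The function $\chi$ vanishes where $y=0$ and is positive elsewhere. Being upper semicontinuous, it is continuous on $\overline B$.

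We claim that $\chi(x+ise_1)=o(s)$ as $s\to0^+$, for each real $x$. Lift this path to a smooth path $\rho_s$ with $\rho_0$ unitary, and put $b(g)=\frac{d}{ds}\big|_{s=0}\rho_s(g)\rho_0(g)^{-1}$. For a random word $g=f_1\cdots f_N$, subadditivity gives
$$N\chi(\rho_s)\leq\Ex\log\|\rho_s(g)\|\leq s\,\Ex\|b(g)\|+O_N(s^2),\qquad b(g)=\sum_j\mathrm{Ad}\,\rho_0(f_1\cdots f_{j-1})\,b(f_j).$$
Replacing each $b(f_j)$ by its mean $\bar b$ changes the sum by a martingale, of expected size $O(\sqrt N)$. The new sum has mean square $\sum_{i,j}\langle\mathsf A^{|i-j|}\bar b,\bar b\rangle$ in the Hilbert--Schmidt norm, where $\mathsf A=\Ex\,\mathrm{Ad}\,\rho_0(f_1)$. The operator $\mathsf A$ is self-adjoint, and $\|\mathsf A\|<1$ because the words of even length fix no non-zero vector. So $\Ex\|b(g)\|=O(\sqrt N)$, and the claim follows by letting $N\to\infty$.

Now put $\Psi=\chi+\delta\operatorname{Re}\sum z_i^2-\delta'y_1$. If $\delta>0$ is small, and then $\delta'>0$ is small, $\Psi$ is positive on $\partial B$, while $\Psi(0)=0$. By the claim, $\Psi$ has no local minimum with $y=0$. Hence $O=\{\Psi<\min\Psi+\kappa\}$ is relatively compact in $B\cap X$ for small $\kappa>0$. If $\mu=(dd^c\Psi)^{3r-3}$ vanished on $O$, the comparison principle of Bedford and Taylor \cite{BT} would give $\Psi\geq\min_{\partial O}\Psi$ on $O$, which is false.
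\end{proof}

\subsection{Multiplicities}

Let $H=SL_2(\C[\epsilon]/\epsilon^2)=\mathfrak{sl}_2\rtimes G$. A point of $H^r$ is a pair $(\rho,v)$ with $v\in T_\rho R$, and the trace of a word $g$ at this point is $\tr g+\epsilon\,\partial_v\tr g$. Fix a compact set $\Xi\subset\Omega$. Let $\mathcal K$ be the set of pairs such that $\rho$ is conjugate to a point of $\Xi$ and $v$ is not tangent to the orbit of $\rho$. The next lemma follows Margulis's construction of free groups of affine transformations \cite{Ma}.

\begin{lemma}\label{pingpong}
Each point of $\mathcal K$ has a neighborhood in $H^r$ with the following property. There is a free subgroup $F'\subset F$ of rank two, generated by words of even length, such that $\partial_v\tr g\neq0$ throughout the neighborhood for all $g\in F'\setminus\{1\}$.
\end{lemma}

\begin{proof}
First we find a word $\alpha$ which is loxodromic at $\rho$ and has $\partial_v\tr\alpha\neq0$. Suppose there is none, and let $g\in F$. By Zariski density there is a loxodromic word $h$ whose two fixed points are not exchanged by $g$. Then $\tr(h^jg)$ is unbounded as $j\to+\infty$ or as $j\to-\infty$, and $h^jg$ is loxodromic for two consecutive values of $j$. The recursion $\tr(h^{j+1}g)+\tr(h^{j-1}g)=\tr h\tr(h^jg)$ now gives $\partial_v\tr g=0$. As $g$ is arbitrary, $v$ is tangent to the orbit, a contradiction.

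Choose a conjugate $\beta$ of $\alpha$ which shares no fixed point with $\alpha$. Let $\lambda$ be their common eigenvalue of modulus greater than one, a holomorphic function near $\rho$ with $\partial_v\lambda\neq0$. As $N\to\infty$, the four matrices $\lambda^{-N}\alpha^{\pm N}$, $\lambda^{-N}\beta^{\pm N}$ converge uniformly near $\rho$ to projectors of rank one. The product of two of these projectors is non-zero unless they come from inverse letters. Let $g$ be a cyclically reduced word of length $p$ in $\alpha^{\pm N},\beta^{\pm N}$. Ping-pong on small cones around the four attracting lines shows that, for large $N$, the dominant eigenvalue of $g$ is $\lambda^{Np}f_g$ with $C^{-p}\leq|f_g|\leq C^p$. Neither $C$ nor the neighborhood depends on $N$ or $g$. Since $\log|f_g|$ is pluriharmonic, $\partial_v\log f_g=O(p)$ on a smaller neighborhood. The logarithmic derivative of the eigenvalue is thus $p(N\partial_v\log\lambda+O(1))$, which is not zero for large $N$. We take $F'=\langle\alpha^N,\beta^N\rangle$ with $N$ large and even.
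\end{proof}

\begin{lemma}\label{diffuse}
The set $\mathcal K\subset H^r$ is diffuse.
\end{lemma}

\begin{proof}
Conjugations of $H$ and rescalings of $\epsilon$ are linear automorphisms of $H$. Using them, we may restrict to the compact set of pairs in which $\rho\in\Xi$ and $v$ is a unit vector orthogonal to the orbit. It is then enough to work in one of the neighborhoods of Lemma \ref{pingpong}.

We first bound $\Pr(w\in H')$ for a proper algebraic subgroup $H'\subset H$. If the projection of $H'$ to $G$ is not surjective, Theorem \ref{BBthm} gives the bound $e^{-cn}$. Otherwise $H'\cap\mathfrak{sl}_2$ is a proper $G$-submodule, hence zero, and $H'$ is conjugate to $G$. All traces in $H'$ then lie in $\C$. If $F_0\subset F$ is the preimage of $H'$, it follows that $F'$ acts freely on $F/F_0$. By Kesten's theorem \cite{Ke}, the average of the two generators of $F'$ and their inverses has norm $\sqrt3/2$ on $\ell^2(F/F_0)$. These four elements occur with positive probability as random words of some fixed even length. So the Markov operator of the random walk on $F/F_0$ has norm at most $e^{-c}$, with $c>0$ depending only on $F'$. Again $\Pr(w\in H')\leq e^{-cn}$.

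We pass from subgroups to subvarieties by the usual induction on dimension, compare \cite{BB}. Let $\theta_j(n,D)$ be the supremum of $\Pr(w\in V)$ over algebraic sets $V\subset H$ of dimension at most $j\leq5$ and degree at most $D$. Let $V$ be irreducible of dimension $j$, split $w=ab$ into halves, and let $a'$ be an independent copy of $a$. Then
$$\Pr(w\in V)^2\leq\Pr(b\in a^{-1}V\cap a'^{-1}V)\leq\Pr(a'a^{-1}V=V)+\theta_{j-1}(\lceil n/2\rceil,D^2).$$
The stabilizer of $V$ is a proper algebraic subgroup, so the first term is exponentially small. Summing over components and using induction gives $\theta_j(n,D)\leq CD^Ce^{-cn}$, with new constants.
\end{proof}

\begin{proposition}\label{reduced}
With overwhelming probability, the scheme $R_{\mathbf w}$ is smooth at each of its points in $\Xi$.
\end{proposition}

\begin{proof}
By Proposition \ref{dimension} we may assume that $R_{\mathbf w}\cap R^\circ$ is a finite union of orbits. Suppose that $R_{\mathbf w}$ is singular along an orbit which meets $\Xi$. Consider the pairs $(\rho,v)$ with $\rho$ in this orbit and $v$ tangent to $R_{\mathbf w}$ but not to the orbit. They form a locally closed subset of $\mathcal K$, of dimension at least $7$, on which $\mathbf w=1$ in $H^k$. Only countably many sets arise in this way, so a very general affine subspace $\Pi\subset\C^{8r}$ of codimension $7$ meets all of them. The variety $H^r\cap\Pi$ has dimension $6r-7<6k$. Lemma \ref{diffuse} and Proposition \ref{avoid} complete the proof.
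\end{proof}

By the Borel--Cantelli lemma, almost surely all multiplicities in any given compact subset of $X$ are equal to one for large $n$. Together with Theorem \ref{main} and Proposition \ref{nonzero}, this proves Theorem \ref{count}.

\end{document}
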